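# The exact sum capacity of the weak Gaussian interference channel at low power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sum capacity, and each weighted sum capacity, of the two-user Gaussian interference channel for all cross gains $a,b<1$ at all sufficiently small powers. The formulas are exact, not asymptotic. For the sum rate, treating interference as noise is optimal if $a+b<1$, and time division is optimal if $a+b>1$. For two-sided weak interference, the previous exact results required $\sqrt a+\sqrt b<1$. The converse rests on a dimension-free inequality for the divergence of channel outputs from Gaussian laws.

## 1. Introduction

Consider the channel
$$Y_1=X_1+\sqrt a\,X_2+Z_1,\qquad Y_2=X_2+\sqrt b\,X_1+Z_2,$$
with standard Gaussian noises, average power constraints $P_1,P_2$, and $0\le a,b<1$. For weights $\lambda_1,\lambda_2>0$, let $C_\lambda$ be the maximum of $\lambda_1R_1+\lambda_2R_2$ over the capacity region. Rates are in nats, and $c(x)=\frac12\log(1+x)$.

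### Previous results

The capacity region is known under strong interference [2,3]. The sum capacity is known for one-sided and mixed interference [4,7]. Under weak interference the region is known to within half a bit [5], its corner points are known [9], and further outer bounds are given in [10].

For $0<a,b<1$, the best exact sum-capacity result is due to Shang, Kramer and Chen [6], Motahari and Khandani [7], and Annapureddy and Veeravalli [8]. They showed that treating interference as noise (TIN) is optimal if
$$\sqrt a\,(1+bP_1)+\sqrt b\,(1+aP_2)\le1 .$$
For $a=b$ this requires $a<1/4$, however small the powers are.

Beyond this range, even the second-order term at low power, the wideband slope, was undetermined. Caire, Tuninetti and Verdú [11] showed that time division (TDMA) has suboptimal slope outside a certain region of gains. For $a=b$, Shen and Høst-Madsen [12] gave the achievable sum slope $\max\{4/(1+2a),2\}$, with a matching converse for $a<1/4$.

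The threshold $a=1/2$ is known when one optimizes over Gaussian inputs with TIN [13]. The difficulty is to exclude all other codes. Gaussian inputs are not always extremal: Hermite perturbations can beat them [14,15].

A recent finite-alphabet TIN theorem appears in [16]. The preprints [17,18] assert general optimality of Gaussian codebooks, the latter in a model with independent-use signaling ensembles. We have not verified those assertions and do not use them.

### New results

Define
$$f(p,q)=\lambda_1c\Big(\frac p{1+aq}\Big)+\lambda_2c\Big(\frac q{1+bp}\Big),$$
$$T(p,q)=\sup_{0<\alpha<1}\Big\{\lambda_1\alpha\, c\Big(\frac p\alpha\Big)+\lambda_2(1-\alpha)\,c\Big(\frac q{1-\alpha}\Big)\Big\}.$$
These are the weighted rates of TIN and TDMA. Let $\hat f$ be the least concave majorant of $f$ on $[0,\infty)^2$. Time sharing with power control gives $\max(f,T)\le\hat f\le C_\lambda$. Put
$$\rho=\frac{\lambda_1a+\lambda_2b}{\sqrt{\lambda_1\lambda_2}},\qquad \rho'=\frac{\lambda_1a^{3/2}+\lambda_2b^{3/2}}{\sqrt{\lambda_1\lambda_2}}.$$

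**Theorem 1.** For all $0\le a,b<1$ and $\lambda_1,\lambda_2>0$ there is $P_0>0$ such that, whenever $0<P_1,P_2\le P_0$,
$$C_\lambda=\hat f(P_1,P_2).$$
This value is $f(P_1,P_2)$ if $\rho<1$, and $T(P_1,P_2)$ if $\rho>1$. In particular, at all sufficiently small powers,
$$C_{\rm sum}=\begin{cases}c\big(\frac{P_1}{1+aP_2}\big)+c\big(\frac{P_2}{1+bP_1}\big),&a+b<1,\\[4pt] c(P_1+P_2),&a+b>1.\end{cases}$$

**Corollary.** As $P_1,P_2\to0$,
$$C_\lambda=\frac{\lambda_1P_1+\lambda_2P_2}2-\frac{\lambda_1P_1^2+\lambda_2P_2^2+2\min(\rho,1)\sqrt{\lambda_1\lambda_2}\,P_1P_2}4+o(P_1^2+P_2^2).$$

Thus the slope achieved in [12] is optimal for every $a<1$. Also, since $\inf_\lambda\rho=2\sqrt{ab}$, TDMA is second-order optimal for all weights exactly when $ab\ge1/4$. Section 7 covers complex channels.

The proof uses compactness and gives no numerical value for $P_0$. Since $P_0$ depends on the weights, we do not claim the entire capacity region at a fixed power.

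### The main inequality

Let $\gamma_\Sigma$ denote the centered Gaussian law with covariance $\Sigma$, and let $Z\sim\gamma_I$ be independent noise. Take independent centered vectors $X_1,X_2\in\mathbb R^n$ and reference matrices $K_1,K_2\succeq0$. For $V=\alpha_1X_1+\alpha_2X_2$, put
$$K_V=\alpha_1^2K_1+\alpha_2^2K_2,\qquad N(V)=D\big(V+Z\,\|\,\gamma_{I+K_V}\big).$$
For $0<\theta\le1$ and any functional $H$ of such vectors, write
$$\begin{aligned}\mathcal L[H]={}&\lambda_1\big\{(1-\theta)H(X_1)+\theta H(X_1+\sqrt aX_2)-\theta H(\sqrt aX_2)\big\}\\+{}&\lambda_2\big\{(1-\theta)H(X_2)+\theta H(X_2+\sqrt bX_1)-\theta H(\sqrt bX_1)\big\}.\end{aligned}$$

**Theorem 2.** If $\theta\rho'<1$, there is $\delta>0$ with the following property. For every $n$, all independent centered bounded $X_1,X_2\in\mathbb R^n$, and all $0\preceq K_i\preceq\delta I$ with $K_i\preceq\operatorname{Cov}X_i$, we have $\mathcal L[N]\ge0$.

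### Method

We take the low-power viewpoint of Gursoy, Poor and Verdú [1]. There the second-order behavior of mutual information is governed by the divergence of the output from a Gaussian law. That divergence is asymptotically a quadratic form when the input has limited peakedness, and the quadratic form blows up when the peaks are too high.

An arbitrary code obeys no peakedness constraint, but a loosely similar distinction appears inside the code. We extract a stable component $\mu(X)$ that adds over independent signals and contributes a quadratic form to the divergence. We then prove that an independent signal cannot cancel the rest of the divergence.

We also use Hermite grading as in [14], transport bounds as in [9], Föllmer's entropy bound [21], and direction-dependent control of Brownian noise in the spirit of Eldan [22]. The use of Fiedler's inequality follows Nair and Ng [19].

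## 2. Theorem 2 implies Theorem 1

If $\rho\le1$, take $\theta=1$. If $\rho>1$, take $\theta\in(0,1]$ with $\theta\rho'<1<\theta\rho$. Since $\rho'\le\max(\sqrt a,\sqrt b)\,\rho$, this is possible, and $\theta\rho'<1$ in both cases. Let $\delta$ be given by Theorem 2. We may decrease it. Put
$$f_0(p,q)=\lambda_1c(p)+\lambda_2c(q),\qquad f_\theta=\theta f+(1-\theta)f_0.$$

**A concave majorant.** Let $\psi$ be $f$, $\hat f$ or $T$ according as $\rho<1$, $\rho=1$ or $\rho>1$. We claim that, for small $\delta$, $\psi$ is concave on $[0,\delta]^2$ and
$$f_\theta\le\psi\le(\lambda_1p+\lambda_2q)/2\quad\text{on }[0,\delta]^2.\tag{1}$$
The upper bound and the case $\rho=1$ are immediate. For $\rho<1$, the Hessian of $f$ at the origin is
$$-\frac12\begin{pmatrix}\lambda_1&\lambda_1a+\lambda_2b\\ \lambda_1a+\lambda_2b&\lambda_2\end{pmatrix},$$
which is negative definite.

The function $T$ is concave because its defining expression is jointly concave in $(p,q,\alpha)$. Choose $\alpha=\sqrt{\lambda_1}p/(\sqrt{\lambda_1}p+\sqrt{\lambda_2}q)$, taking a limit if $pq=0$. Since $c(x)/x$ is $\frac14$-Lipschitz,
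$$T\ge f_0-\tfrac12\sqrt{\lambda_1\lambda_2}\,pq.\tag{2}$$
Also,
$$c(p)-c\Big(\frac p{1+aq}\Big)=-\frac12\log\Big(1-\frac{apq}{(1+p)(1+aq)}\Big)\ge\frac{apq}{2(1+\delta)^2},$$
and likewise for user 2. Hence $f_\theta\le T$ once $(1+\delta)^2\le\theta\rho$. This proves the claim.

**The converse.** Given a code of length $n$, let $X_i$ be the transmitted codewords minus their means. Obtain $K_i$ by capping the eigenvalues of $\operatorname{Cov}X_i$ at $\delta$, and put $\Delta_i=\operatorname{Cov}X_i-K_i$.

Let $H(V)=h(V+Z)-h(Z)$. Then
$$I(X_1;Y_1)=H(X_1+\sqrt aX_2)-H(\sqrt aX_2)\le H(X_1),$$
and similarly for user 2. By Fano's inequality it suffices to prove $\mathcal L[H]\le n\psi(P_1,P_2)$.

With $\Delta_V=\operatorname{Cov}V-K_V$,
$$H(V)=\tfrac12\log\det(I+K_V)+\tfrac12\operatorname{tr}\big((I+K_V)^{-1}\Delta_V\big)-N(V).$$
Apply $\mathcal L$ to each of the three terms. The last contributes at most zero by Theorem 2.

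For the first term, list the eigenvalues $p_j$ of $K_1$ increasingly and the eigenvalues $q_j$ of $K_2$ decreasingly. Fiedler's inequality [20] says that the determinant of a sum of two positive semidefinite matrices is at most the product of the sums of their oppositely ordered eigenvalues. So this term contributes at most
$$\sum_jf_\theta(p_j,q_j)\le n\,\psi(\operatorname{tr}K_1/n,\operatorname{tr}K_2/n).$$

In the second term, the matrix multiplying $\Delta_1/2$ is
$$\lambda_1(1-\theta)(I+K_1)^{-1}+\lambda_1\theta(I+K_1+aK_2)^{-1}+\lambda_2\theta b\big[(I+K_2+bK_1)^{-1}-(I+bK_1)^{-1}\big].$$
It is at most $\lambda_1(I+K_1)^{-1}$, and $K_1=\delta I$ on the range of $\Delta_1$. The same holds for user 2. Therefore
$$\frac{\mathcal L[H]}n\le\psi\Big(\frac{\operatorname{tr}K_1}n,\frac{\operatorname{tr}K_2}n\Big)+\sum_i\frac{\lambda_i}{2(1+\delta)}\frac{\operatorname{tr}\Delta_i}n.\tag{3}$$

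Let $(s_1,s_2)$ be a supergradient of $\psi$ at $(P_1,P_2)\in(0,\delta)^2$. By (1),
$$s_1(\delta-P_1)\ge f_\theta(\delta,P_2)-\psi(P_1,P_2)\longrightarrow\lambda_1c(\delta)\quad\text{as }P_1,P_2\to0,$$
and similarly for $s_2$. Since $c(\delta)/\delta>1/(2(1+\delta))$, we have $s_i\ge\lambda_i/(2(1+\delta))$ at small powers. Because $\operatorname{tr}(K_i+\Delta_i)\le nP_i$, the right side of (3) is then at most $\psi(P_1,P_2)$. Thus $C_\lambda\le\psi\le\hat f\le C_\lambda$. ∎

**Proof of the corollary.** For $\rho<1$, expand $f$. For $\rho\ge1$, (2) gives the lower bound. For the upper bound, $\hat f$ is nonincreasing in $a$ and $b$, so we may decrease the gains until $\rho$ is just below $1$ and use the first case. ∎

## 3. Stable Brownian functionals

We prove Theorem 2 by contradiction along a sequence indexed by $\nu$. Fix dimensions $n=n_\nu$, scales $m=m_\nu>0$, and a nonprincipal ultrafilter on the indices. The symbols $\lim$, $O(m)$ and $o(m)$ refer to this ultrafilter. We suppress $\nu$. The parameters $d,L,r,s,t$ do not depend on it.

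Write $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm. For sequences of random vectors put
$$\|V\|^2=\lim\mathbb E|V|^2/m,\qquad\langle V,V'\rangle=\lim\mathbb E[V\cdot V']/m.$$
Write $V\approx V'$ if $\|V-V'\|=0$. Brownian motions are standard and $n$-dimensional. Integrals without limits are over $[0,1]$.

Let $\mathcal H$ consist of sequences of $\mathbb R^n$-valued functionals $\Phi(B)$ of a Brownian path with $\|\Phi\|<\infty$, modulo $\approx$. It is an ultraproduct of Hilbert spaces, hence a Hilbert space. With $\beta$ an independent Brownian motion, the following contractions act on $\mathcal H$:

- $\mathsf E_t$, conditional expectation given the path up to time $t$.
- $\Pi_k$, projection onto the $k$th Wiener chaos.
- $\mathsf T_r\Phi(B)=\mathbb E_\beta\Phi(rB+\sqrt{1-r^2}\,\beta)$, which multiplies the $k$th chaos by $r^k$.
- The isometry $\mathsf V_s\Phi(B)=\Phi(s^{-1/2}B_{s\,\cdot})$, for $0<s\le1$.
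- Its adjoint $\mathsf V_s^*\Phi(B)=\mathbb E_\beta\Phi\big(t\mapsto\sqrt sB_{(t/s)\wedge1}+\beta_{(t-s)_+}\big)$.

We have $\mathsf E_s=\mathsf V_s\mathsf V_s^*$. On functions of $B_1$ alone, $\mathsf V_s^*=\mathsf T_{\sqrt s}$. Put
$$\mathsf J=\int\mathsf E_t\,dt,\qquad[\Phi,\Psi]=\langle\Phi,\mathsf J\Psi\rangle,\qquad[\Phi]=[\Phi,\Phi]^{1/2}.$$
The $\mathsf E_t$ are increasing projections, so the Riemann sum for $\mathsf J$ with $j$ equal steps has operator-norm error at most $1/j$. The operator $\mathsf J$ is positive semidefinite and commutes with $\mathsf T_r$ and $\Pi_k$.

**Definition.** A pair $(B,B')$ is *close* if there are filtrations $\mathcal F_t\subset\mathcal G_t$ such that $B$ is an $\mathcal F$-Brownian motion, $B'$ is a $\mathcal G$-Brownian motion, and
$$B_t=B'_t+M_t+\int_0^tw_s\,ds,$$
where:

- $M$ is a continuous $\mathcal G$-martingale with $\mathbb E|M_1|^2=O(m)$.
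- $w$ is $\mathcal G$-progressive, and $\mathbb E\int|w_t|^2dt<\infty$ for each $\nu$.
- $\mathbb E[w_tw_t^\top\mid\mathcal F_t]\preceq\epsilon I+R_t$, for numbers $\epsilon\ge0$ with $\lim\epsilon=0$ and symmetric matrices $R_t$ with $\mathbb E\int|R_t|^2dt=O(m)$.

Call $\Phi\in\mathcal H$ *stable* if $\Phi(B)\approx\Phi(B')$ for every close pair. The stable elements form a closed subspace $\mathcal S$. Let $\mathsf S$ be the orthogonal projection onto it.

**Lemma 3.** $\mathsf S$ commutes with $\mathsf T_r,\mathsf V_s,\mathsf V_s^*,\mathsf E_t,\mathsf J$ and $\Pi_k$.

*Proof.* Apply the path transformation defining $\mathsf T_r$, $\mathsf V_s$ or $\mathsf V_s^*$ to both members of a close pair, using the same independent $\beta$. The resulting pair is close, since $M$ and $w$ are only rescaled in size and time. By Jensen's inequality these operators preserve $\mathcal S$. This family is closed under adjoints, so its members commute with $\mathsf S$.

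The remaining operators lie in the norm-closed algebra that the family generates. For $\Pi_k$, use that $2^{-k}$ is an isolated point of the spectrum of $\mathsf T_{1/2}$. ∎

The next lemma computes $\mathsf S$ by adaptively replacing a small part of the Brownian motion with fresh noise.

**Lemma 4 (resampling).** Let $F:\mathbb R^n\to\mathbb R^n$ be polynomial maps of degree at most $d$, with $F=F(B_1)\in\mathcal H$. For each $L>0$ there is a continuous symmetric matrix process $0\preceq A_t\preceq I$, adapted to independent Brownian motions $(B,\beta)$, with the following properties. Put
$$A'_t=(I-A_t^2)^{1/2},\qquad dB^\sharp=A\,dB+A'd\beta,\qquad F_L(B)=\mathbb E[F(B_1^\sharp)\mid B].$$

1. $B^\sharp$ is a Brownian motion, $\mathbb E\int\operatorname{tr}(I-A_t)dt=O(m)$, and $(B^\sharp,B)$ is close.
2. $F(B_1^\sharp)=\mathbb EF+\int G\,dB+\int G'd\beta$, with $\|G_t\|_{\rm op}\le L$.
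3. $L^2\lim m^{-1}\mathbb E\int|I-A_t|^2dt\to0$ as $L=2^{-j}\to0$.
4. $F_L\to\mathsf SF$ weakly in $\mathcal H$ as $L\to0$.
5. If $F(z)=Mz$ with $M$ symmetric, then $F_L=\phi_L(M)B_1$, where $\phi_L(x)=Lx/\sqrt{L^2+x^2}$.

*Proof.* **Construction.** Let $F^t(z)=\mathbb EF(z+B_1-B_t)$. The list of tensors $\Xi_t=(\nabla^jF^t(B_t))_{j=0}^d$ solves the linear equation $d\Xi=\Lambda(\Xi)\,dB$, where
$$\Lambda(\Xi)x=(\Xi^{(1)}x,\dots,\Xi^{(d)}x,0)$$
and each product contracts the last index. We have $|\Lambda(\Xi)|\le|\Xi|$. The Hermite expansion gives $\mathbb E|\Xi_t|^2\le C_d\,\mathbb E|F|^2$, with $C_d$ independent of $n$.

Define, as functions of $\Xi$,
$$A=L(L^2I+\Lambda^\top\Lambda)^{-1/2},\qquad\sigma=\Lambda A,\qquad\sigma'=\Lambda A'.$$
Then $\sigma$ and $\sigma'$ result from applying $\phi_L$ and $x|x|/\sqrt{L^2+x^2}$ to the singular values of $\Lambda$. These odd functions are $1$-Lipschitz and $2$-Lipschitz respectively.

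For symmetric matrices $S,S'$ with eigenpairs $(x_i,e_i)$ and $(x_j',e_j')$,
$$|\phi(S)-\phi(S')|^2=\sum_{i,j}(\phi(x_i)-\phi(x_j'))^2(e_i\cdot e_j')^2\le\operatorname{Lip}(\phi)^2|S-S'|^2.$$
Apply this to the dilations $\left(\begin{smallmatrix}0&\Lambda\\ \Lambda^\top&0\end{smallmatrix}\right)$. It follows that $\sigma$ is $1$-Lipschitz and $\sigma'$ is $2$-Lipschitz in $\Xi$. Also $\|\sigma\|_{\rm op}\le L$ and $|\sigma|\le|\Xi|$.

Now let $\Xi$ instead be the strong solution, with the same initial value, of
$$d\Xi=\sigma(\Xi)\,dB+\sigma'(\Xi)\,d\beta,\tag{4}$$
and put $A_t=A(\Xi_t)$. By Lévy's characterization, $B^\sharp$ is a Brownian motion. Equation (4) reads $d\Xi=\Lambda(\Xi)dB^\sharp$, so uniqueness gives $\Xi_t=(\nabla^jF^t(B_t^\sharp))_j$. In particular, **the law of $\Xi$ does not depend on $L$**.

**Properties 1, 2, 3 and 5.** Properties 2 and 5 follow from the zeroth component of (4).

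A singular value $x$ of $\Lambda$ gives an eigenvalue of $I-A$ that is at most $\min(1,x^2/L^2)$. Thus $\operatorname{tr}(I-A)\le|\Xi|^2/L^2$. Since $\mathbb E|B_1^\sharp-B_1|^2=2\mathbb E\int\operatorname{tr}(I-A)dt$, property 1 follows.

For $x>0$,
$$\sum_{L\in2^{\mathbb Z}}L^2\min(1,x^4/L^4)\le3x^2.$$
Because the law of $\Xi$ is independent of $L$, every finite sum of the quantities in property 3 is at most $3C_d\|F\|^2$. They therefore tend to zero.

**Property 4.** Take any close pair $(B,B')$, and take $\beta$ independent of $\mathcal G_1$. Let $\Xi,\Xi'$ solve (4) driven by $(B,\beta)$ and $(B',\beta)$. Then
$$d(\Xi-\Xi')=(\sigma(\Xi)-\sigma(\Xi'))dB'+(\sigma'(\Xi)-\sigma'(\Xi'))d\beta+\sigma(\Xi)dM+\sigma(\Xi)w\,dt.$$
The integral against $M$ has second moment at most $L^2\mathbb E|M_1|^2$. Since $\Xi_t$ is measurable with respect to $\mathcal F_t$ and $\beta$,
$$\mathbb E|\sigma(\Xi_t)w_t|^2\le\mathbb E\operatorname{tr}\big(\sigma^\top\sigma(\epsilon I+R_t)\big)\le\epsilon\,\mathbb E|\Xi_t|^2+L\,\mathbb E\big[|\Xi_t||R_t|\big].$$
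Gronwall's inequality, followed by averaging over $\beta$, gives
$$\|F_L(B)-F_L(B')\|^2\le C(L+L^2),$$
where $C$ may depend on $F$ and the pair, but not on $L$.

The continuous seminorm $\Phi\mapsto\|\Phi(B)-\Phi(B')\|$ is weakly lower semicontinuous. Hence every weak cluster point of the bounded family $F_L$, as $L\to0$, is stable. For any stable $\Psi$, property 1 gives
$$\langle F_L,\Psi\rangle=\langle F(B_1^\sharp),\Psi(B)\rangle=\langle F(B_1^\sharp),\Psi(B^\sharp)\rangle=\langle F,\Psi\rangle.$$
So the only cluster point is $\mathsf SF$. ∎

## 4. The stable component of a signal

A *signal* is a sequence of centered random vectors $X\in\mathbb R^n$ with all moments finite, together with numbers $\kappa=\kappa_X\ge0$ such that $\lim\kappa=0$. Its reference matrix is $\kappa I$. As before, references add under independent sums and scale quadratically. Put
$$N(X)=D(X+Z\,\|\,\gamma_{(1+\kappa)I}),\qquad\mathfrak n(X)=\lim N(X)/m.$$

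In Sections 4 and 5, $Z$ denotes a Brownian motion independent of the signals. Observe $Y_t=tX+Z_t$, with filtration $\mathcal F_t$. Let $\hat X_t$ and $C_t$ be the conditional mean and covariance of $X$. Both are functions of $Y_t$.

By standard filtering theory [23], the innovation $B_t=Y_t-\int_0^t\hat X_sds$ is an $\mathcal F$-Brownian motion, and $d\hat X=C\,dB$. Define
$$U_t=\mathbb E[X-\kappa Z_t\mid\mathcal F_t]=(1+\kappa t)\hat X_t-\kappa Y_t,\qquad u_t=\frac{U_t}{1+\kappa t},\qquad R_t=C_t-\frac\kappa{1+\kappa t}I.$$
Then $U_0=0$ and $dU=(1+\kappa t)R\,dB$. So $U$ is a martingale and
$$\mathbb E\int|R_t|^2dt\le\mathbb E|U_1|^2.\tag{5}$$
Differentiating $Y_t/(1+\kappa t)$ gives
$$Y_1=\int k_t\,(dB_t+u_tdt),\qquad k_t=\frac{1+\kappa}{1+\kappa t}.\tag{6}$$
The vector $u_t$ is the difference between the true conditional mean and the one computed under the prior $\gamma_{\kappa I}$. The mismatched-estimation identity [24] therefore reads
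$$N(\sqrt sX)=\frac12\int_0^s\mathbb E|u_t|^2dt.\tag{7}$$

Call $X$ *admissible* if $\|U_1\|<\infty$. Call it *regular* if, in addition, $\|U_1-U_s\|\to0$ as $s\uparrow1$. For admissible $X$, define
$$g_X(Z_1)=\mathbb E[U_1\mid Z],\qquad\mu(X)=\mathsf Sg_X.$$
We have $B_t=Z_t+\int_0^tw_sds$, where $w_t=X-\hat X_t$ has conditional second moment $C_t$. By (5), **the pair $(B,Z)$ is close**. Consequently
$$\langle\mu(X),\Psi\rangle=\langle U_1,\Psi(Z)\rangle=\langle U_1,\Psi(B)\rangle\qquad(\Psi\in\mathcal S).\tag{8}$$

**Lemma 5.** Let $X,W$ be independent admissible signals, and let $0\le s\le1$.

(a) $X+W$ is admissible, and $\mu(X+W)=\mu(X)+\mu(W)$.

(b) $\sqrt sX$ is admissible, and $\mu(\sqrt sX)=\sqrt s\,\mathsf T_{\sqrt s}\,\mu(X)$.

(c) If $\operatorname{Cov}X\succeq\kappa_XI$ and $\operatorname{Cov}W\succeq\kappa_WI$, then
$$[\mu(X),\mu(\sqrt sW)]\ge-s^{3/2}[\mu(X)][\mu(W)].$$

*Proof.* (a) Observe $X$, $W$ and $S=X+W$ with the same noise $Z$. Superscripts identify the signal. By independence, $U_1^X=\mathbb E[X-\kappa_XZ_1\mid Y^X,W]$, and symmetrically for $W$. The tower property gives
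$$U_1^S=\mathbb E[U_1^X+U_1^W\mid Y^S].$$
Thus $S$ is admissible. For stable $\Psi$,
$$\langle\mu(S),\Psi\rangle=\langle U_1^X+U_1^W,\Psi(B^S)\rangle=\langle U_1^X+U_1^W,\Psi(Z)\rangle.$$
Now use (8).

(b) Let $s>0$, and observe $\sqrt sX$ with noise $s^{-1/2}Z_{s\,\cdot}$. Its $U$-process is $\sqrt sU_{s\,\cdot}$. For stable $\Psi$, the functional $\mathsf V_s\Psi$ is stable and depends only on the path up to time $s$. Hence
$$\langle\mu(\sqrt sX),\Psi\rangle=\sqrt s\,\langle U_s,(\mathsf V_s\Psi)(B)\rangle=\sqrt s\,\langle U_1,(\mathsf V_s\Psi)(B)\rangle=\sqrt s\,\langle\mathsf V_s^*\mu(X),\Psi\rangle.$$
By Lemma 3, $\mathsf V_s^*\mathsf Sg_X=\mathsf S\mathsf V_s^*g_X=\mathsf S\mathsf T_{\sqrt s}g_X=\mathsf T_{\sqrt s}\mu(X)$.

(c) Split the pairing according to $\Pi_0$, $\Pi_1$ and $I-\Pi_0-\Pi_1$. The first part vanishes because $\mathbb EU_1=0$. On the range of the last projection, $\sqrt s\,\mathsf T_{\sqrt s}$ has norm at most $s^{3/2}$ and commutes with $\mathsf J$. It remains to show that $[\Pi_1\mu(X),\Pi_1\mu(W)]\ge0$.

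Since $\mathbb E[\hat X_1Z_1^\top]=\mathbb E[\hat X_1(Y_1-X)^\top]=\mathbb EC_1$, we have $\Pi_1g_X=MZ_1$ with
$$M=\mathbb E[U_1Z_1^\top]=(1+\kappa)\mathbb EC_1-\kappa I.$$
The orthogonal decomposition $X-\kappa Z_1=U_1+(1+\kappa)(X-\hat X_1)$ gives
$$\mathbb E[U_1U_1^\top]+(1+\kappa)^2\mathbb EC_1=\operatorname{Cov}X+\kappa^2I\succeq\kappa(1+\kappa)I.$$
Thus $M\succeq-\mathbb E[U_1U_1^\top]$. Writing $M=M_+-M_-$ for its positive and negative parts, we obtain $\operatorname{tr}M_-=O(m)$.

Since $|\phi_L(M_-)|^2\le L\operatorname{tr}M_-$, Lemma 4 shows that $\Pi_1\mu(X)=\mathsf S\Pi_1g_X$ is the weak limit of $\phi_L(M_+)Z_1$. These are linear functionals with positive semidefinite matrices. The same holds for $W$. For positive semidefinite $Q,Q'$,
$$[QZ_1,Q'Z_1]=\tfrac12\lim\operatorname{tr}(QQ')/m\ge0.$$
Taking the two weak limits in turn finishes the proof. ∎

## 5. Only the stable component can be cancelled

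**Proposition 6.** If $X$ is admissible, $W$ is regular, and they are independent, then
$$\mathfrak n(X+W)\ge\mathfrak n(W)+[\mu(X),\mu(W)]+\tfrac12[\mu(X)]^2.$$

*Proof.* We subtract a stable drift from the observation of $X+W$, which lowers the divergence by at least the two displayed quadratic terms. We then use convexity to show that at least $\mathfrak n(W)$ remains.

Put $\Phi=\mu(X)$ and $S=X+W$. Unmarked processes, and $\kappa$, belong to $X$.

Let $F=(\Pi_0+\dots+\Pi_d)g_W$ and $\epsilon_d=\|g_W-F\|$. For a function $g$ of the endpoint,
$$\mathbb E|(I-\mathsf E_s)g|^2=\sum_k(1-s^k)\,\mathbb E|\Pi_kg|^2.$$
Since $\mathbb E[U_s^W\mid Z]$ depends only on $Z$ up to time $s$,
$$(1-s^d)\epsilon_d^2\le\|(I-\mathsf E_s)g_W\|^2\le\|U_1^W-U_s^W\|^2.$$
Regularity therefore gives $\epsilon_d\to0$ as $d\to\infty$.

**Step 1: a coupling.** Fix $d$ and $L=2^{-j}$. Apply Lemma 4 to $F$, using the innovation $B$ of $X$ and a Brownian motion $\beta$ independent of $(X,W,Z)$. Define
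$$dZ^\sharp=A\,dZ+A'd\beta=dB^\sharp-Aw\,dt.$$
This is a Brownian motion in a filtration containing $(X,W)$ at time zero. So it is independent of $(X,W)$. By Lemma 4(1), $(Z^\sharp,Z)$ is close.

Put $\Gamma=\int k_t\,dB_t^\sharp\sim\gamma_{(1+\kappa)I}$. By (6),
$$X+Z_1^\sharp=\Gamma+\int k_tu_tdt+\int(I-A_t)w_tdt+\int(1-k_t)\,d(B^\sharp-B)_t.$$
Since $|1-k_t|\le\kappa$, it follows that
$$X+Z_1^\sharp-\Gamma\approx\int U_tdt+\int(I-A_t)w_tdt.\tag{9}$$
The right side has finite norm, because
$$\mathbb E|(I-A_t)w_t|^2=\mathbb E\operatorname{tr}\big((I-A_t)^2C_t\big)\le\kappa\,\mathbb E|I-A_t|^2+\mathbb E\big[|I-A_t||R_t|\big].$$

**Step 2: subtracting the drift.** Observe $S$ with noise $Z^\sharp$, and let $B^S$ be its innovation. The pairs $(B^S,Z^\sharp)$, $(Z^\sharp,Z)$, $(B,Z)$ and $(B^\sharp,B)$ are all close. Since $\mathsf J\Phi$ is stable,
$$(\mathsf J\Phi)(B^S)\approx(\mathsf J\Phi)(B^\sharp).\tag{10}$$
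Put $v_t=(\mathsf E_t\Phi)(B^S)$ and
$$Y'=S+Z_1^\sharp-\int k_t^Sv_tdt=\int k_t^S\big(dB_t^S+(u_t^S-v_t)dt\big).$$

A Brownian motion with an added adapted drift $\xi$ has divergence at most $\frac12\mathbb E\int|\xi_t|^2dt$ from Wiener measure [21]. By data processing,
$$D':=D(Y'\|\gamma_{(1+\kappa_S)I})\le\tfrac12\mathbb E\int|u_t^S-v_t|^2dt.$$
Expand the square and use $\mathbb E[U_t^S\cdot v_t]=\mathbb E[U_1^S\cdot v_t]$. By (7), (8) and Lemma 5(a),
$$\lim\frac{D'}m\le\mathfrak n(S)-[\mu(S),\Phi]+\tfrac12[\Phi]^2=\mathfrak n(S)-[\mu(W),\Phi]-\tfrac12[\Phi]^2.\tag{11}$$

**Step 3: convexity.** Let $\ell$ be the log-density of $W+\Gamma$ relative to $\gamma_{(1+\kappa_S)I}$, and put $\tau=1/(1+\kappa)$. The Lebesgue log-density of $W+\Gamma$ is $-\tau|y|^2/2$ plus a log-Laplace transform, which is convex. Hence $\nabla^2\ell\succeq-\kappa_WI$. Nonnegativity of divergence gives $D'\ge\mathbb E\ell(Y')$. Therefore, with $\eta=Y'-W-\Gamma$,
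$$D'\ge\mathbb E\ell(W+\Gamma)+\mathbb E[\nabla\ell(W+\Gamma)\cdot\eta]-\tfrac12\kappa_W\mathbb E|\eta|^2.\tag{12}$$
By (9) and (10),
$$\eta\approx\eta_0:=\int U_tdt+\int(I-A_t)w_tdt-(\mathsf J\Phi)(B^\sharp).$$
So the last term of (12) is $o(m)$. By (7), its first term is $N(\sqrt\tau W)=N(W)-o(m)$.

Direct differentiation and regularity give
$$\nabla\ell(W+Z_\tau/\tau)=\frac\tau{1+\kappa_W\tau}U_\tau^W\approx U_1^W.\tag{13}$$
In particular, $\nabla\ell(W+\Gamma)$ has finite norm. Put $\chi(z)=\mathbb E\nabla\ell(W+z)$. Since $(\Gamma,\eta_0)$ is independent of $W$, (12) becomes
$$\lim D'/m\ge\mathfrak n(W)+\langle\chi(\Gamma),\eta_0\rangle.\tag{14}$$

Conditioning (13) on $Z$ gives $\chi(Z_\tau/\tau)\approx g_W(Z_1)$. If $\zeta,\zeta'$ are jointly Gaussian standard vectors with cross-covariance $\omega I$, where $0\le\omega\le1$, then
$$\mathbb E|F(\zeta)-F(\zeta')|^2\le2(1-\omega^d)\,\mathbb E|F|^2.$$
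Apply this to $(Z_1,Z_\tau/\sqrt\tau)$ and to $(\sqrt\tau\,\Gamma,B_1^\sharp)$. In both cases $\lim\omega=1$. Since $\Gamma$ and $Z_\tau/\tau$ have the same law,
$$\|\chi(\Gamma)-F(B_1^\sharp)\|\le\epsilon_d.\tag{15}$$

**Step 4: the remaining pairing vanishes.** The path $B^\sharp$ is a function of $(Y,\beta)$. In (14) we may therefore replace $\eta_0$ by $\bar\eta=\mathbb E[\eta_0\mid Y,\beta]$. This changes only its middle term. With $Q_t=\int_0^t(I-A_s)ds$, integration by parts shows that this term becomes
$$\int(I-A_t)(\hat X_1-\hat X_t)dt=\int Q_tC_t\,dB_t\approx\int Q_tR_t\,dB_t.$$
The last step uses $|Q_t|^2\le\int|I-A_s|^2ds$, Lemma 4(1), and $\lim\kappa=0$.

As $0\preceq Q_t\preceq I$, (5) yields $\|\bar\eta\|\le3\|U_1\|$, uniformly in $d$ and $L$. By (15),
$$\langle\chi(\Gamma),\eta_0\rangle\ge\langle F(B_1^\sharp),\bar\eta\rangle-3\epsilon_d\|U_1\|.\tag{16}$$

We pair $F(B_1^\sharp)$ with the three terms of $\bar\eta$ and let $L=2^{-j}\to0$. First, by Lemma 4(4), the martingale property, and (8),
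$$\Big\langle F(B_1^\sharp),\int U_tdt\Big\rangle=\Big\langle F_L(B),\int U_tdt\Big\rangle\longrightarrow\Big\langle(\mathsf SF)(B),\int U_tdt\Big\rangle=\langle(\mathsf{JS}F)(B),U_1\rangle=[\mathsf SF,\Phi].$$
Second, by Itô's isometry and Lemma 4(2),(3),
$$\Big|\Big\langle F(B_1^\sharp),\int Q_tR_tdB_t\Big\rangle\Big|\le L\Big(\lim\frac1m\mathbb E\int|I-A_t|^2dt\Big)^{1/2}\|U_1\|\longrightarrow0.$$
Third, since $\mathsf J\Phi$ is stable,
$$\langle F(B_1^\sharp),(\mathsf J\Phi)(B^\sharp)\rangle=\langle F,\mathsf J\Phi\rangle=[\mathsf SF,\Phi].$$
The first and third contributions cancel, so $\langle F(B_1^\sharp),\bar\eta\rangle\to0$.

Combine (11), (14) and (16). Letting $L\to0$ and then $d\to\infty$ proves the proposition. ∎

## 6. Proof of Theorem 2

Suppose the theorem fails. For $\delta=1/\nu$ choose a counterexample, and set
$$m=N(\sqrt aX_2)+N(\sqrt bX_1).$$
Since $\mathcal L[N]<0$, we have $m>0$, and the limits
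$$\Sigma_1=\lim N(X_1+\sqrt aX_2)/m,\qquad\Sigma_2=\lim N(X_2+\sqrt bX_1)/m$$
are finite.

Let $\tilde X_i$ be $X_i$ plus an independent Gaussian vector of covariance $\delta I-K_i$. Regard it as a signal with $\kappa=\delta$. Then $\operatorname{Cov}\tilde X_i\succeq\delta I$. For $s\le1$, data processing gives
$$N\big(\sqrt s(\alpha_1\tilde X_1+\alpha_2\tilde X_2)\big)\le N(\alpha_1X_1+\alpha_2X_2).\tag{17}$$
Put $n_i(s)=\mathfrak n(\sqrt s\tilde X_i)$.

**Step 1: $n_i(s)$ is finite for $s<1$.** We use two bounds involving the quadratic Wasserstein distance:
$$W_2^2(\pi,\gamma_\Sigma)\le2\|\Sigma\|_{\rm op}D(\pi\|\gamma_\Sigma),\qquad D(\pi*\gamma_\Sigma\|\pi'*\gamma_\Sigma)\le\tfrac12\|\Sigma^{-1}\|_{\rm op}W_2^2(\pi,\pi').$$
The first is Talagrand's inequality [25]. The second follows from joint convexity of divergence.

Let $G\sim\gamma_{aK_2}$ be independent of everything else. The first bound gives $W_2^2(\sqrt aX_2+Z,G+Z)=O(m)$, and adding the independent vector $X_1$ to both does not increase this distance. It also gives $W_2^2(X_1+\sqrt aX_2+Z,\gamma_{I+K_1+aK_2})=O(m)$. By the triangle inequality,
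$$W_2^2(X_1+G+Z,\gamma_{I+K_1+aK_2})=O(m).$$
Convolve both laws with the Gaussian of covariance $(s^{-1}-1+\delta)I-K_1-aK_2$. For fixed $0<s<1$ and large $\nu$, this matrix is at least $\frac12(s^{-1}-1)I$. The second bound gives $N(\sqrt s\tilde X_1)=O(m)$. User 2 is symmetric.

**Step 2: regularity.** Put $e_i(s)=\|U_s^{\tilde X_i}\|^2$. Second moments of a martingale are nondecreasing. By (7) and Step 1, $e_i$ is therefore finite and nondecreasing on $[0,1)$. Upper and lower Riemann sums give
$$n_i(s)=\frac12\int_0^se_i(t)\,dt.$$
Thus $n_i$ is continuous and convex on $[0,1)$, with $n_i(0)=0$. For $s<1$ the signal $\sqrt s\tilde X_i$ is admissible. It is regular if $s=0$ or if $e_i$ is continuous at $s$.

If $0<a<a'<1$ and $\delta\le1/a-1/a'$, data processing gives
$$N(\sqrt a\tilde X_2)\le N(\sqrt aX_2)\le N(\sqrt{a'}\tilde X_2).$$
Hence $\lim N(\sqrt aX_2)/m=n_2(a)$. This is trivial if $a=0$. Likewise $\lim N(\sqrt bX_1)/m=n_1(b)$. Consequently
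$$n_2(a)+n_1(b)=1.\tag{18}$$
For every $t<1$, $\mathcal L[N]<0$ and (17) imply
$$0\ge\lambda_1\{(1-\theta)n_1(t)+\theta(\Sigma_1-n_2(a))\}+\lambda_2\{(1-\theta)n_2(t)+\theta(\Sigma_2-n_1(b))\}.\tag{19}$$

**Step 3: the stable components vanish.** Let $t\uparrow1$ through values for which $\sqrt t\tilde X_1$, $\sqrt t\tilde X_2$, $\sqrt{ta}\tilde X_2$ and $\sqrt{tb}\tilde X_1$ are all regular. Only countably many values are excluded. Put $x_i(t)=[\mu(\sqrt t\tilde X_i)]$.

Apply Proposition 6 with $(X,W)$ equal in turn to
$$(\sqrt t\tilde X_1,\,0),\qquad(\sqrt t\tilde X_1,\,\sqrt{ta}\tilde X_2),\qquad(\sqrt{ta}\tilde X_2,\,\sqrt t\tilde X_1).$$
Using (17) and Lemma 5(c), we obtain
$$n_1(t)\ge\tfrac12x_1^2,\tag{20}$$
$$\Sigma_1\ge n_2(ta)+\tfrac12x_1^2-a^{3/2}x_1x_2,\tag{21}$$
$$\Sigma_1\ge n_1(t)-a^{3/2}x_1x_2.\tag{22}$$
The same inequalities hold with the users exchanged and $b$ in place of $a$.

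Insert (20), (21) and their counterparts into (19):
$$\tfrac12\lambda_1x_1^2+\tfrac12\lambda_2x_2^2-\theta\rho'\sqrt{\lambda_1\lambda_2}\,x_1x_2\le\theta\lambda_1\big(n_2(a)-n_2(ta)\big)+\theta\lambda_2\big(n_1(b)-n_1(tb)\big).$$
The left side is a positive definite quadratic form because $\theta\rho'<1$. The right side tends to zero. Hence $x_1(t),x_2(t)\to0$.

**Step 4: the contradiction.** Now (21) and its counterpart give $\Sigma_1\ge n_2(a)$ and $\Sigma_2\ge n_1(b)$. By (19) both are equalities. So $\Sigma_1+\Sigma_2=1$ by (18).

Inequality (22) and its counterpart give $n_i(1-)\le\Sigma_i$. By convexity of $n_i$,
$$1=n_2(a)+n_1(b)\le a\,n_2(1-)+b\,n_1(1-)\le a\Sigma_2+b\Sigma_1\le\max(a,b)<1.$$
This contradiction proves Theorem 2, and with it Theorem 1. ∎

## 7. Complex channels

Theorem 1 also holds, with all rates doubled, for unit-variance circular complex noise and cross coefficients $\sqrt a\,e^{i\varphi_1}$, $\sqrt b\,e^{i\varphi_2}$ with arbitrary phases. Circular Gaussian codebooks give achievability.

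For the converse, work in $\mathbb R^{2n}$. Each interfering signal is now multiplied by an orthogonal matrix $O$, and its reference matrix is conjugated by $O$. The bounds in Section 2 are unchanged, since Fiedler's bound depends only on eigenvalues and conjugation preserves the semidefinite order.

In Section 6 we need only $N(OX)=N(X)$ and $[\mu(OX)]=[\mu(X)]$. The first is rotation invariance. For the second, the unitary map $\Phi(B)\mapsto O\Phi(O^\top B)$ maps $\mathcal S$ onto itself, commutes with $\mathsf J$, and sends $g_X$ to $g_{OX}$.

## References

"IT" denotes *IEEE Transactions on Information Theory*.

1. M. C. Gursoy, H. V. Poor, S. Verdú, The noncoherent Rician fading channel, Part II: Spectral efficiency in the low-power regime, arXiv:cs/0501067.
2. T. S. Han, K. Kobayashi, A new achievable rate region for the interference channel, IT 27 (1981).
3. H. Sato, The capacity of the Gaussian interference channel under strong interference, IT 27 (1981).
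4. I. Sason, On achievable rate regions for the Gaussian interference channel, IT 50 (2004).
5. R. Etkin, D. Tse, H. Wang, Gaussian interference channel capacity to within one bit, IT 54 (2008).
6. X. Shang, G. Kramer, B. Chen, A new outer bound and the noisy-interference sum-rate capacity for Gaussian interference channels, IT 55 (2009).
7. A. S. Motahari, A. K. Khandani, Capacity bounds for the Gaussian interference channel, IT 55 (2009).
8. V. S. Annapureddy, V. V. Veeravalli, Gaussian interference networks: Sum capacity in the low-interference regime and new outer bounds on the capacity region, IT 55 (2009).
9. Y. Polyanskiy, Y. Wu, Wasserstein continuity of entropy and outer bounds for interference channels, IT 62 (2016).
10. A. Gohari, C. Nair, Outer bounds for multiuser settings: The auxiliary receiver approach, IT 68 (2022).
11. G. Caire, D. Tuninetti, S. Verdú, Suboptimality of TDMA in the low-power regime, IT 50 (2004).
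12. M. Shen, A. Høst-Madsen, The wideband slope of interference channels: The large bandwidth case, arXiv:1010.5661.
13. Y. Zhao, G. J. Pottie, Optimal spectrum management in multiuser interference channels, arXiv:1102.3758.
14. E. Abbe, L. Zheng, A coordinate system for Gaussian networks, arXiv:1002.2271.
15. J. Liu, Stability of the Gaussian stationary point in the Han–Kobayashi region for Z-interference channels, arXiv:2209.00163.
16. X. Qu, L. Fan, J. Chen, J. Wang, Z. Dong, Local stability of treating interference as noise: An explicit sum-capacity guarantee, arXiv:2611.35489.
17. A. K. Khandani, On the optimality of Gaussian code-books for signaling over a two-users weak Gaussian interference channel, arXiv:2501.14941.
18. J. M. Cioffi, The Gaussian multiuser channel capacity region, arXiv:2609.17212.
19. C. Nair, D. Ng, Invariance of the Han–Kobayashi region with respect to temporally-correlated Gaussian inputs, IT 65 (2019).
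20. M. Fiedler, Bounds for the determinant of the sum of Hermitian matrices, *Proc. Amer. Math. Soc.* 30 (1971).
21. J. Lehec, Representation formula for the entropy and functional inequalities, *Ann. Inst. H. Poincaré Probab. Statist.* 49 (2013).
22. R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, *Geom. Funct. Anal.* 23 (2013).
23. R. S. Liptser, A. N. Shiryaev, *Statistics of Random Processes I*, 2nd ed., Springer, 2001, Chapters 7–8.
24. S. Verdú, Mismatched estimation and relative entropy, IT 56 (2010).
25. M. Talagrand, Transportation cost for Gaussian and other product measures, *Geom. Funct. Anal.* 6 (1996).
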